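\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cspn}{\overline{span}}
\newcommand*{\R}{\mathbb R}
\newcommand*{\C}{\mathbb C}
\newcommand*{\N}{\mathbb N}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Mat}{\mathbb M}
\newcommand*{\Cst}{\mathrm C^*}
\newcommand*{\Cont}{\mathrm C}
\newcommand*{\K}{\mathrm K}
\newcommand*{\E}{\mathrm E}
\newcommand*{\A}{\mathcal A}
\newcommand*{\Bis}{\mathcal S}
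\newcommand*{\Hils}{\mathcal H}
\newcommand*{\Fock}{\mathcal F}
\newcommand*{\As}{\mathfrak A}
\newcommand*{\Bor}{\mathfrak B}
\newcommand*{\SK}{\mathfrak K}
\newcommand*{\rg}{\mathrm r}
\newcommand*{\sr}{\mathrm d}
\newcommand*{\ima}{\mathrm i}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Baum--Connes for non-Hausdorff groupoids]{The Baum--Connes conjecture and the Universal Coefficient Theorem for non-Hausdorff \'etale groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Tu's theorem to \'etale groupoids whose arrow space is not Hausdorff. If such a groupoid has the Haagerup property, then the full \(\Cst\)-algebra of any Fell bundle over it is built, in \(\E\)-theory, from its restrictions to open subgroupoids covered by finitely many bisections. This is the Baum--Connes conjecture in its localisation form. It implies that every nuclear \(\Cst\)-algebra of a second countable \'etale groupoid satisfies the Universal Coefficient Theorem. The proof makes Borel functions continuous by passing to spaces of states, localises the Bott--Dirac operator in the norm topology of a Hilbert space, and glues local factorisations.
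\end{abstract}

\maketitle

\section{Introduction}

An \'etale groupoid is a topological groupoid \(G\) whose range and source maps are local homeomorphisms onto a locally compact Hausdorff unit space \(X\). Its space of arrows is often not Hausdorff. This happens for holonomy groupoids of foliations, for groupoids of germs, and for the groupoids of inverse semigroups and self-similar groups.

Buss, Meyer and Zhu \cite{BMZ} describe non-Hausdorff symmetries by crossed modules and name a Baum--Connes conjecture for them as a goal. Buss and Meyer \cite{BM} treat the case of one object. They express crossed products by crossed modules of groups through group crossed products and fibres, and they note that the resulting way to compute \(\K\)-theory differs from the localisation approach of \cite{MN}. Their method divides by the closure of the identity. It does not carry over to groupoids, where the closure of the units need not be a subgroupoid. In this article we prove the conjecture, in its localisation form and for full crossed products, for second countable \'etale groupoids with the Haagerup property. These include all amenable ones.

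Call an open subgroupoid \(H\subseteq G\) \emph{small} if finitely many bisections cover it. In a discrete group, these are the finite subgroups. Let \(G\) have the Haagerup property and let \(\A\) be a Fell bundle over \(G\). Theorem~\ref{the:main} says that
\[
\Cst(G,\A)\in\bigl\langle \Cst(H,\A) : H\subseteq G\text{ small}\bigr\rangle,
\]
where the brackets denote the localising subcategory of \(\E\)-theory generated by these algebras. Thus a morphism of Fell bundles induces an isomorphism on \(\K_*(\Cst(G,-))\) once it does so for all small subgroupoids. For a discrete group, this principle is equivalent to the Baum--Connes conjecture with coefficients for full crossed products (see \cite{CEO,MN}). If \(X\) is finite-dimensional, then it suffices to test the morphism on finite subgroups of isotropy groups. Only fibres and crossed products by finite groups remain, and both are elementary operations in the sense of \cite{BM}.

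Small groupoids have \(\Cst\)-algebras of type I. We deduce that the reduced \(\Cst\)-algebra of any second countable \'etale groupoid satisfies the Universal Coefficient Theorem (UCT) of \cite{RS} as soon as it is nuclear. There is no assumption on the isotropy groups or on the dimension of \(X\).

For groups, the Baum--Connes conjecture under the Haagerup property is due to Higson and Kasparov \cite{HK}. Tu \cite{Tu} proves it for Hausdorff groupoids and deduces the UCT. Twists are added in \cite{BL,KLS}, and the localisation approach is developed in \cite{BP}, always for Hausdorff groupoids. Mart\'inez \cite{Martinez} constructs an assembly map for semigroup crossed products. Amenability and nuclearity of non-Hausdorff groupoids are studied in \cite{BGHL,BuMa}, in \cite{BGHL} through Timmermann's Hausdorff cover \cite{Timmermann}. That cover changes the \(\K\)-theory. To our knowledge, neither Tu's theorem nor the UCT was known for amenable non-Hausdorff groupoids in general.

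Tu's proof starts from a continuous proper function of negative type. A continuous function that vanishes on the units vanishes on their closure, so even amenable groupoids may have no such function (Example~\ref{exa:bundle}). We start from a Borel function instead. It becomes continuous over a bundle of state spaces \(Z\to X\), and a convexity argument provides asymptotically equivariant sections of this bundle. The resulting affine action on a Hilbert space is not proper. It is proper modulo certain arrows, however, and the sections can be chosen so that these arrows become units in \(G\). A second use of the same construction turns this weak properness into an invariant open cover. The Bott--Dirac operator then gives factorisations through small subgroupoids over the members of this cover, and we glue them.

Several ingredients are borrowed. The convexity argument is Day's, and Renault \cite{Renault} uses it to compare Borel and topological amenability. The weighted Bott--Dirac operator and the rescaling of the affine action come from \cite{HK}. Like Nishikawa \cite{Nishikawa}, we avoid describing a proper algebra explicitly. The gluing algebra is modelled on that of Kasparov and Skandalis \cite{KS}. We use neither the theorem of Higson and Kasparov nor that of Tu. Groupoids that are not \'etale and essential \(\Cst\)-algebras are not treated here.

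\section{Fell bundles over \'etale groupoids}
\label{sec:Fell}

Throughout, \(G\) is a second countable \'etale groupoid with locally compact Hausdorff unit space \(X\), range map \(\rg\) and source map \(\sr\). Compact subsets of \(G\) need not be Hausdorff. Bisections are open. If \(s\) is a bisection and \(x\in\rg(s)\), then \(s_x\) is the arrow in \(s\) with range \(x\). We put \(G^x\defeq\rg^{-1}(x)\).

We fix a countable base \(\Bis\) of bisections that contains \(X\) and is closed under products, inverses and finite intersections. We require each \(s\in\Bis\) other than \(X\) to lie in a compact set.

Fell bundles are upper semicontinuous, separable and saturated. Let \(\A\) be a Fell bundle over \(G\) and let \(A\defeq\Cst(G,\A)\) be its full cross-sectional \(\Cst\)-algebra. Let \(A_s\subseteq A\) be the space of \(\Cont_0\)-sections over a bisection \(s\). Saturatedness gives \(\cspn A_sA_{s'}=A_{ss'}\). For an open subset \(O\subseteq G\), let \(A(O)\) be the closed span of the spaces \(A_s\) with \(s\subseteq O\). From now on, products of subspaces denote closed linear spans.

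A \emph{\(G\)-space} is a second countable, locally compact Hausdorff space \(Y\) with a continuous \(G\)-action and a proper anchor map \(Y\to X\). Let \(Y^s\) be the preimage of \(\rg(s)\). A bisection \(s\) gives a homeomorphism \(Y^{s^{-1}}\to Y^s\). For \(O\subseteq Y\), let \(sO\) be the image of \(O\cap Y^{s^{-1}}\). For a function \(b\) on \(Y\), let \(s\cdot b\) be \(b\circ s^{-1}\) on \(Y^s\) and zero elsewhere. We write \((g,y)\) for the arrow from \(g^{-1}y\) to \(y\) in \(G\ltimes Y\).

Let \(A[Y]\) be the full \(\Cst\)-algebra of the pull-back of \(\A\) to \(G\ltimes Y\); so \(A[X]=A\). It is the universal \(\Cst\)-algebra generated by the Banach spaces \(\Cont_0(Y)A_s\) for \(s\in\Bis\), subject to their products, their involutions, and the inclusions for \(s\subseteq s'\) (see \cite{BE,BMinv}).

\begin{definition}
An open subgroupoid of \(G\) is \emph{small} if it is contained in a finite union of bisections.
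\end{definition}

\begin{lemma}
\label{lem:small}
If \(H\) is small, then \(\Cst(H,\A)\cong A(H)\). This algebra is of type I if \(A_X\) is.
\end{lemma}

\begin{proof}
Let \(\pi\) be an irreducible representation of \(\Cst(H,\A)\). The associated representation of \(\Cont_0(H\cap X)\) has a closed invariant support \(O\). Any two nonempty, relatively open, invariant subsets of \(O\) meet because \(\ker\pi\) is prime. By Baire's theorem, \(O\) contains a dense orbit. Orbits of \(H\) are finite, so \(O\) is a single orbit. Hence \(\pi\) factors through \(\Cst(H|_O,\A)\), and \(H|_O\) is a finite groupoid.

The regular representation of \(\Cst(H|_O,\A)\) is faithful, and it is contained in the restriction of the regular representation of \(A\). So \(\pi\) factors through \(A(H)\). This proves the first claim. The same representation embeds \(\Cst(H|_O,\A)\) into the compact operators on a Hilbert module over \(\bigoplus_{x\in O}\A_x\). This algebra and its subalgebras are of type I if \(A_X\) is.
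\end{proof}

\begin{definition}
\label{def:Haagerup}
The groupoid \(G\) has the \emph{Haagerup property} if there is a Borel function \(\psi\colon G\to[0,\infty)\) such that
\begin{enumerate}
\item \(\psi\) is of negative type: \(\psi|_X=0\), \(\psi(g^{-1})=\psi(g)\), and \(\sum_{i,j} c_ic_j\psi(g_i^{-1}g_j)\le0\) for all \(g_1,\dotsc,g_n\in G^x\) and real \(c_i\) with \(\sum c_i=0\);
\item \(\psi\) is bounded on compact sets;
\item for compact \(C\subseteq X\) and \(R>0\), the set of \(g\) with \(\rg(g),\sr(g)\in C\) and \(\psi(g)\le R\) lies in a compact set.
\end{enumerate}
\end{definition}

Following \cite{Renault}, \(G\) is \emph{amenable} if there are functions \(m_n\ge0\) in the span of the spaces \(\Cont_\mathrm c(s)\), \(s\in\Bis\), whose restrictions \(m_n^x\) to \(G^x\) satisfy \(\norm{m_n^x}_1\to1\) and \(\norm{g\,m_n^{\sr(g)}-m_n^{\rg(g)}}_1\to0\), uniformly on compact subsets of \(X\) and \(G\), respectively.

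\begin{lemma}
\label{lem:amenable}
Amenable groupoids have the Haagerup property.
\end{lemma}

\begin{proof}
After passing to a subsequence, \(\psi(g)\defeq\sum_n\norm{g\,m_n^{\sr(g)}-m_n^{\rg(g)}}_1\) is bounded on compact sets. It is Borel, and it is of negative type because the \(\ell^1\)-metric is. Each \(m_n\) vanishes outside a compact set \(K_n\). Given \(C\), choose more than \(R\) indices \(n\) with \(\norm{m_n^x}_1\ge1/2\) on \(C\). If \(\rg(g),\sr(g)\in C\) and \(g\) lies in none of the corresponding compact sets \(K_nK_n^{-1}\), then \(\psi(g)>R\).
\end{proof}

\begin{example}
\label{exa:bundle}
Let \(\Gamma\) be an infinite countable group with the Haagerup property. Let \(G\) be the quotient of \(\Gamma\times[0,1]\) that collapses the fibres over \((0,1]\) to points. Extending a proper function of negative type on \(\Gamma\) by zero shows that \(G\) has the Haagerup property. It is amenable if \(\Gamma\) is. The units are dense in \(G\), so every continuous function of negative type on \(G\) is zero.
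\end{example}

\section{Gluing subalgebras in E-theory}
\label{sec:glue}

For a closed subspace \(C\) of a \(\Cst\)-algebra, let
\[
\As C\defeq\Cont_\mathrm b([1,\infty),C)\bigm/\Cont_0([1,\infty),C).
\]
An asymptotic morphism from \(B\) to \(C\) is a \(^*\)-homomorphism \(B\to\As C\). We use the following facts about \(\E\)-theory (see \cite{CH,GHT,MN}). Separable \(\Cst\)-algebras form a triangulated category \(\E\) with countable direct sums. Extensions give exact triangles, inclusions of full hereditary subalgebras are invertible, and inductive limits of sequences are homotopy colimits. A \emph{localising} subcategory is a triangulated subcategory that is closed under countable direct sums. It is then also closed under retracts and inductive limits.

\begin{definition}
A \emph{system} in a separable \(\Cst\)-algebra \(C\) is a family of \(\Cst\)-subalgebras \(C_I\), indexed by the nonempty finite subsets \(I\) of \(\N=\{1,2,\dotsc\}\), with \(C_I\subseteq C_{I'}\) for \(I\supseteq I'\). It is \emph{covering} if there are ideals \(J_i\subseteq C\) with dense sum such that each \(C_I\) is a full hereditary subalgebra of \(\bigcap_{i\in I}J_i\). An asymptotic morphism from \(B\) to \(C\) \emph{respects} given systems if it maps \(B_I\) into \(\As C_I\) for all \(I\).
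\end{definition}

\begin{proposition}
\label{pro:glue}
Let \(f\in\E(B,C)\) be a composite of finitely many asymptotic morphisms between algebras with systems, each respecting the systems. If the system in \(B\) is covering, then \(f\) factors through an object of the localising subcategory generated by the algebras \(C_I\).
\end{proposition}

\begin{proof}
For \(y\in\R^{2k}\), let \(I(y)\) be the set of indices where \(y\) attains its maximum. The sets \(\Delta_I\defeq\{y: I(y)\subseteq I\}\) are open. For any algebra \(C\) with a system, put
\[
T_k(C)\defeq\{f\in\Cont_0(\R^{2k},C) : f(y)\in C_{I(y)}\text{ for all }y\}.
\]
A partition of unity shows that this is the closed span of the subalgebras \(\Cont_0(\Delta_I)\otimes C_I\) for \(I\subseteq\{1,\dotsc,2k\}\). The set \(\{y:I(y)=I\}\) is closed in \(\Delta_I\) and homeomorphic to \(\R^{2k+1-|I|}\). So \(|I(y)|\) defines a finite filtration of \(T_k(C)\) whose subquotients are finite sums of suspensions of the algebras \(C_I\).

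Suppose that the system is covering. We claim that the inclusion
\begin{equation}
\label{eq:Tk}
T_k(C)\subseteq\Cont_0(\R^{2k})\otimes(J_1+\dotsb+J_{2k})
\end{equation}
is invertible in \(\E\). By the filtration above, we may assume \(C_I=\bigcap_{i\in I}J_i\). For an irreducible representation \(\pi\), let \(I(\pi)\defeq\{i\le2k:\pi(J_i)\neq0\}\). Then \(T_k(C)\) is the ideal defined by the open condition \(I(y)\subseteq I(\pi)\). Filter \(J_1+\dotsb+J_{2k}\) by \(|I(\pi)|\). Over the subquotient where \(I(\pi)=I\), the cokernel of \eqref{eq:Tk} is the tensor product of that subquotient with \(\Cont_0(\R^{2k}\setminus\Delta_I)\). The set \(\R^{2k}\setminus\Delta_I\) is defined by \(\max_{i\in I}y_i\le\max_{i\notin I}y_i\). It is empty or homeomorphic to \(\R^{2k-1}\times[0,\infty)\). So its function algebra is contractible, and the claim follows.

Now we let \(k\) vary. The identity map \(\mathbb S^3\to\mathrm{SU}(2)\) gives an injective \(^*\)-homomorphism \(\Cont_0(\R)\to\Cont_0(\R\times\R^2)\otimes\Mat_2\) that is invertible in \(\E\). The open embedding
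\[
\R^{2k}\times\R^2\to\R^{2k+2},\qquad (y,\theta_1,\theta_2)\mapsto(y,\max y-e^{\theta_1},\max y-e^{\theta_2}),
\]
preserves \(I(y)\). Together they make the algebras \(\Cont_0(\R\times\R^{2k})\otimes\Mat_{2^k}\) an inductive system of \(\E\)-equivalences. Its limit \(\Sigma\) is equivalent to \(\Cont_0(\R)\). They also define
\[
T(C)\defeq\varinjlim\Cont_0(\R)\otimes\Mat_{2^k}\otimes T_k(C)\subseteq\Sigma\otimes C.
\]
This algebra lies in the localising subcategory generated by the \(C_I\). The inclusion \(T(B)\subseteq\Sigma\otimes B\) is invertible in \(\E\) by \eqref{eq:Tk}.

The algebra \(T(C)\) is spanned by elementary tensors coming from \(\Cont_0(\Delta_I)\otimes C_I\). Hence an asymptotic morphism that respects systems, tensored with \(\Sigma\), restricts to the subalgebras \(T(-)\). Thus \(\mathrm{Id}_\Sigma\otimes f\) factors through \(T(C)\). Desuspending finishes the proof.
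\end{proof}

\section{Making Borel functions continuous}
\label{sec:Borel}

Let \(Y\) be a \(G\)-space. Let \(\Bor\) be a separable unital \(\Cst\)-algebra of bounded Borel functions on \(Y\) that contains \(\Cont_0(Y)\) and satisfies \(s\cdot\Bor\subseteq\Bor\) for all \(s\in\Bis\). Any norm separable set of bounded Borel functions lies in such an algebra. Define
\[
Y^\sharp\defeq\{(y,\nu) : y\in Y,\ \nu\text{ a state on }\Bor,\ \nu(f)=f(y)\text{ for all }f\in\Cont_0(Y)\},
\]
with the weak\(^*\) topology on states. If \((y,\nu)\in Y^\sharp\), then \(\nu(fb)=f(y)\nu(b)\) for \(f\in\Cont_0(Y)\) and \(b\in\Bor\). So \(\nu\) respects all equalities and inequalities that hold in a neighbourhood of \(y\). We shall use this often. It shows, in particular, that
\[
g\cdot(y,\nu)\defeq\bigl(gy,\ b\mapsto\nu(s^{-1}\cdot b)\bigr)\qquad\text{for }g\in s\in\Bis
\]
is well defined and makes \(Y^\sharp\) a \(G\)-space.

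\begin{lemma}
\label{lem:sections}
Let \(\mathcal O\) be a countable set of open subsets of \(Y\) whose characteristic functions lie in \(\Bor\). There is a \(\Cont_0(Y)\)-linear \(^*\)-homomorphism \(\sigma\colon\Cont_0(Y^\sharp)\to\As\Cont_0(Y)\) such that
\begin{enumerate}
\item \(\sigma(s\cdot\varphi)=s\cdot\sigma(\varphi)\) for \(s\in\Bis\) and \(\varphi\in\Cont_0((Y^\sharp)^{s^{-1}})\);
\item for \(O\in\mathcal O\), \(\sigma\) maps \(\Cont_0(\{(y,\nu):\nu(1_O)>0\})\) into \(\As\Cont_0(O)\).
\end{enumerate}
\end{lemma}

\begin{proof}
For a positive contraction \(M\colon\Bor\to\Cont_0(Y)\), consider the following continuous error functions:
\begin{alignat*}{2}
&M(f)-f &\qquad&\text{on }Y,\text{ for }f\in\Cont_0(Y);\\
&M(s\cdot b)-s\cdot M(b) &&\text{on }Y^s,\text{ for }s\in\Bis,\ b\in\Bor;\\
&M(1_O) &&\text{on }Y\setminus O,\text{ for }O\in\mathcal O.
\end{alignat*}
They depend affinely on \(M\), and they would vanish if \(M\) were the identity map.

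Fix finitely many errors and restrict them to compact sets. Given finitely many elements of \(\Bor\) and a finite measure \(\mu\) on \(Y\), choose a finite Borel partition of \(Y\) on whose parts these elements are almost constant, and a point \(y_i\) in each part. Approximate the characteristic functions of the parts in \(L^1(\mu)\) by functions \(\varphi_i\ge0\) in \(\Cont_\mathrm c(Y)\) with \(\sum\varphi_i\le1\). Then \(M(b)\defeq\sum b(y_i)\varphi_i\) is close to \(b\) in \(L^1(\mu)\) for the given elements. We may let \(\mu\) dominate any finite set of test measures and their translates under the finitely many \(s\) involved. So zero lies in the weak closure of the convex set of error tuples, and hence in its norm closure.

By separability and linear interpolation, there is a continuous family \((M_t)_{t\ge1}\) for which all errors tend to zero uniformly on compact sets. Extend \(\varphi\in\Cont_0(Y^\sharp)\) to a \(\Cont_0\)-function \(\tilde\varphi\) on the product of \(Y\) and the quasi-state space of \(\Bor\), and let \(\sigma(\varphi)\) be the class of
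\[
t\mapsto\bigl(y\mapsto\tilde\varphi(y,\mathrm{ev}_y\circ M_t)\bigr).
\]
The first type of error shows that all cluster points of \((y_t,\mathrm{ev}_{y_t}\circ M_t)\) for \(t\to\infty\) lie in \(Y^\sharp\). So \(\sigma\) is a well-defined \(\Cont_0(Y)\)-linear \(^*\)-homomorphism. It maps the function \((y,\nu)\mapsto f(y)\nu(b)\) to the class of \(fM_t(b)\).

Such functions with \(f\in\Cont_\mathrm c(Y^{s^{-1}})\) generate the algebra in (1), and those with \(f\in\Cont_\mathrm c(Y)\) and \(b=1_O\) generate the ideal in (2). So the other two types of error give (1) and (2).
\end{proof}

By the universal property, \(\sigma\) induces an asymptotic morphism
\[
\sigma\colon A[Y^\sharp]\to\As A[Y],\qquad\varphi a\mapsto\sigma(\varphi)a.
\]
It is left inverse to the \(^*\)-homomorphism \(A[Y]\to A[Y^\sharp]\) induced by the proper map \(Y^\sharp\to Y\). Hence it is split surjective in \(\E\).

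For any open subset \(O\subseteq Y\), define an open subset \(O^\sharp\subseteq Y^\sharp\) by
\[
\Cont_0(O^\sharp)=\sigma^{-1}(\As\Cont_0(O)).
\]
Then \(O^\sharp\) contains the preimage of \(O\), and
\begin{equation}
\label{eq:sharp}
(O_1\cap O_2)^\sharp=O_1^\sharp\cap O_2^\sharp,\qquad sO^\sharp\subseteq(sO)^\sharp,\qquad
\{\nu(1_O)>0\}\subseteq O^\sharp\ \text{ for }O\in\mathcal O.
\end{equation}

\subsection{An affine action}
\label{sec:affine}

Let \(\psi\) be as in Definition~\ref{def:Haagerup}. For \(s\in\Bis\), put \(\psi_s(x)\defeq\psi(s_x)\) on \(\rg(s)\) and \(\psi_s\defeq0\) elsewhere. Apply Lemma~\ref{lem:sections} to \(Y=X\) and \(\mathcal O=\{\rg(s):s\in\Bis\}\), with an algebra \(\Bor\) that contains all \(\psi_s\). Let \(Z\defeq X^\sharp\).

Let \(z\in Z\) lie over \(x\). For \(g,g'\in G^x\), choose \(s,s'\in\Bis\) with \(g\in s\) and \(g'\in s'\), and write
\[
g\approx_z g'\iff z\in\rg(s\cap s')^\sharp.
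\]
By \eqref{eq:sharp}, this does not depend on \(s\) and \(s'\) and is an equivalence relation on \(G^x\). Moreover, \(g\approx_zg'\) implies \(g''g\approx_{g''z}g''g'\) whenever \(\sr(g'')=x\).

Let \(\Hils\) be the real Hilbert space \(\ell^2(\N)\). Let \(\Isom(\Hils)\) be its group of affine isometries, with the topology of pointwise convergence.

\begin{proposition}
\label{pro:cocycle}
There is a continuous homomorphism \(c\colon G\ltimes Z\to\Isom(\Hils)\) with the following property. For compact \(C\subseteq X\) and \(R>0\), there is a compact set \(K\subseteq G\) such that \(g\) is \(\approx_z\)-equivalent to an element of \(K\) whenever \(\rg(g),\sr(g)\in C\) and \(\norm{c(g,z)(0)}^2\le R\).
\end{proposition}

\begin{proof}
For \(z=(x,\nu)\) and \(g=s_x\), put \(\psi^\sharp(g,z)\defeq\nu(\psi_s)\). This does not depend on \(s\), so it defines a continuous function on \(G\ltimes Z\). Its value at \((s_x,z)^{-1}(s'_x,z)\) is \(\nu(s\cdot\psi_{s^{-1}s'})\), and \(s\cdot\psi_{s^{-1}s'}\) agrees near \(x\) with \(x'\mapsto\psi(s_{x'}^{-1}s'_{x'})\). Hence \(\psi^\sharp\) is of negative type.

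We apply the usual construction. Let \(\Hils_z\) be the separated completion of the finitely supported real functions with sum zero on the range fibre of \(G\ltimes Z\) at \(z\), for the inner product with kernel \(-\frac12\psi^\sharp(\gamma^{-1}\gamma')\). The local sections \(z\mapsto\delta_{(s_x,z)}-\delta_z\) on \(Z^s\) have continuous inner products. They generate a continuous field of Hilbert spaces, and
\[
v\mapsto\gamma v+\delta_\gamma-\delta_{\rg(\gamma)}
\]
is a continuous action on it by affine isometries. Add the constant field \(\Hils\) with the trivial action. The sum is isomorphic to \(Z\times\Hils\) by the stabilisation theorem \cite{Kasparov}. This gives \(c\) with \(\norm{c(\gamma)(0)}^2=\psi^\sharp(\gamma)\).

Let \(C'\) be a compact neighbourhood of \(C\). Choose finitely many compact sets \(K_i\subseteq s_i\in\Bis\) whose union \(K\) contains all arrows with \(\psi\le R+1\) and with range and source in \(C'\). Let \(g=s_x\) and \(z=(x,\nu)\) be as in the statement. The sets \(\rg(K_i)\) are closed. So near \(x\) we have
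\[
\psi_s\ge(R+1)\Bigl(1-\sum_{i\,:\,x\in\rg(K_i)}1_{\rg(s\cap s_i)}\Bigr).
\]
Since \(\nu(\psi_s)\le R\), there is \(i\) with \(x\in\rg(K_i)\) and \(\nu(1_{\rg(s\cap s_i)})>0\). Then \(g\approx_z(s_i)_x\in K\) by \eqref{eq:sharp}.
\end{proof}

\subsection{An invariant cover}
\label{sec:cover}

A \emph{frame} is a nonempty finite subset \(\tau\subseteq\Bis\). Put \(\dom\tau\defeq\bigcap_{u\in\tau}\rg(u)\) and \(\tau_x\defeq\{u_x:u\in\tau,\ x\in\rg(u)\}\subseteq G^x\). For two frames, let
\[
G(\tau,\tau')\defeq\{g\in G:\rg(g)\in\dom\tau,\ \sr(g)\in\dom\tau',\ g\,\tau'_{\sr(g)}=\tau_{\rg(g)}\}.
\]
This set is open because two bisections that share an arrow agree near it. We have \(G(\tau,\tau')^{-1}=G(\tau',\tau)\) and \(G(\tau,\tau')G(\tau',\tau'')\subseteq G(\tau,\tau'')\). The groupoid \(G(\tau,\tau)\) is small, since it is covered by the bisections \(u'u^{-1}\) with \(u,u'\in\tau\).

We now apply Lemma~\ref{lem:sections} to \(Y=Z\) and \(\mathcal O=\{\rg(s)^\sharp:s\in\Bis\}\). The algebra \(\Bor\) is chosen in the proof below. An open subset \(U\subseteq X\) then gives open subsets \(U^\sharp\subseteq Z\) and \(U^{\sharp\sharp}\subseteq Z^\sharp\). The groupoid \(G\) acts on \(Z\times\Hils\) and \(Z^\sharp\times\Hils\) through \(c\).

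\begin{proposition}
\label{pro:cover}
For suitable \(\Bor\), there is an open cover of \(Z^\sharp\times\Hils\) by sets \(V_{j,\tau}\), indexed by \(j\in\N\) and frames \(\tau\), such that each \(V_j\defeq\bigcup_\tau V_{j,\tau}\) is \(G\)-invariant and
\begin{equation}
\label{eq:overlap}
V_{j,\tau}\cap sV_{j,\tau'}\subseteq\rg\bigl(s\cap G(\tau,\tau')\bigr)^{\sharp\sharp}\times\Hils\qquad\text{for all }s\in\Bis.
\end{equation}
\end{proposition}

\begin{proof}
Choose \(f_n\in\Cont_\mathrm c(X,[0,1])\) increasing to \(1\). For \(y=(z,v)\in Z\times\Hils\) over \(x\), put
\[
\chi_n(y)\defeq f_n(x)\max\{0,\min\{1,n-\norm v\}\}.
\]
Fix \(n\) for the moment. Give each \(\approx_z\)-class \(E\subseteq G^x\) the weight \(\sup_{g\in E}\chi_n(g^{-1}y)\in[0,1]\). Let \(F(y)\) be the sum of all weights, and let \(F_\tau(y)\) be the sum of the weights of the classes that meet \(\tau_x\). Write \(F_u\defeq F_{\{u\}}\). The invariance of \(\approx\) gives
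\begin{equation}
\label{eq:F}
F(gy)=F(y),\qquad F_{s\tau}(gy)=F_\tau(y)\qquad\text{for }g\in s\in\Bis.
\end{equation}

Let \(K\) be given by Proposition~\ref{pro:cocycle} for the support of \(f_n\) and \(R=4n^2\). If \(\chi_n(y)>0\) and \(\chi_n(g^{-1}y)>0\), then \(\norm{c(g,z)(0)}\le2n\). Thus
\begin{equation}
\label{eq:window}
\text{if }\chi_n(y)>0,\text{ then every class of positive weight meets }K.
\end{equation}
Let \(K\) be covered by \(N\) bisections. By \eqref{eq:window} and invariance, at most \(N\) classes have positive weight at any \(y\). Each weight is \(1\)-Lipschitz in \(v\). So \(F\) and \(F_\tau\) are bounded by \(N\) and \(2N\)-Lipschitz in \(v\). They are Borel in \(z\) because \(\Bis\) is countable and \(s_x\approx_zs'_x\) is an open condition on \(z\). Hence there is a separable algebra \(\Bor\) as required that contains \(F(\cdot,v)\) and \(F_\tau(\cdot,v)\) for all \(n\), \(\tau\) and \(v\).

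Define continuous functions on \(Z^\sharp\times\Hils\) by \(\hat F(z,\nu,v)\defeq\nu(F(\cdot,v))\), and likewise \(\hat F_\tau\). They also satisfy \eqref{eq:F}. To see this, let \(c_s(z')\) be the value of \(c\) on the arrow over \(s\) with source \(z'\). Then
\[
\lvert F(sz',c_s(z)v)-F(z',v)\rvert\le2N\norm{c_s(z)v-c_s(z')v}.
\]
The right hand side tends to zero for \(z'\to z\). So a state over \(z\) takes the same value on the two functions of \(z'\) on the left. The same argument works for \(F_\tau\).

Let \(j\) enumerate the pairs \((n,m)\in\N^2\). Let \(V_{j,\tau}\) be the set of points over \(\dom\tau\) where
\[
\hat F_u>1/m\quad\text{for all }u\in\tau,\qquad\hat F-\hat F_\tau<1/m.
\]
It is open, and \(sV_{j,\tau}\subseteq V_{j,s\tau}\). So \(V_j\) is invariant.

We check that these sets cover. Let \((z,\nu,v)\) lie over \(x\) and choose \(n\) with \(\chi_n(z,v)>0\). There is a frame \(\tau_0\ni X\) with \(x\in\dom\tau_0\) that covers the part of \(K\) over a neighbourhood of \(x\). By \eqref{eq:window}, \(F(\cdot,v)=F_{\tau_0}(\cdot,v)\) near \(z\). Let \(\tau\) consist of those \(u\in\tau_0\) with \(\hat F_u(z,\nu,v)>0\). It contains \(X\) because \(F_X\ge\chi_n\). Near \(z\), we have \(F-F_\tau\le\sum_{u\in\tau_0\setminus\tau}F_u\). So \(\hat F-\hat F_\tau\) vanishes at \((z,\nu,v)\), and this point lies in \(V_{(n,m),\tau}\) for large \(m\).

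Finally, let \((z,\nu,v)\in V_{j,\tau}\cap V_{j,\tau''}\) and \(u\in\tau\). Near \(z\), we have
\[
F_u\le F-F_{\tau''}+\sum_{u''\in\tau''}1_{\rg(u\cap u'')^\sharp}.
\]
Indeed, either the class defined by \(u\) misses \(\tau''\) and is counted in \(F-F_{\tau''}\), or the last sum is at least \(1\). Apply \(\nu\). Since \(\hat F_u>1/m>\hat F-\hat F_{\tau''}\), some characteristic function in the sum has positive value. So \((z,\nu)\in\rg(u\cap u'')^{\sharp\sharp}\) for some \(u''\in\tau''\). The same holds with the two frames exchanged. Let \(U\) be the intersection of the finitely many sets \(\rg(u\cap u'')\) found in this way. Then \((z,\nu)\in U^{\sharp\sharp}\) by \eqref{eq:sharp}. On \(U\), both frames are defined and \(\tau_x=\tau''_x\). For \(\tau''=s\tau'\), this means \(U\subseteq\rg(s\cap G(\tau,\tau'))\), which proves \eqref{eq:overlap}.
\end{proof}

\section{Localisation over a Hilbert space}
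\label{sec:Hilbert}

Let \(\Fock\) be the tensor product of the symmetric and antisymmetric Fock spaces over the complexification \(\Hils_\C\). Put \(\SK\defeq\Cont_0(\R)\otimes\Comp(\Fock)\). All \(\Cst\)-algebras below are trivially graded. The following proposition needs no properness.

\begin{proposition}
\label{pro:localise}
Let \(Y\) be a \(G\)-space and let \(c\colon G\ltimes Y\to\Isom(\Hils)\) be a continuous homomorphism. There are a separable \(\Cst\)-subalgebra \(B\subseteq\As(\SK\otimes A[Y])\), spanned by closed subspaces \(B_s\) for \(s\in\Bis\), a \(\Cst\)-algebra \(Q\) that acts nondegenerately on \(B\) by multipliers, and ideals \(Q(V)\subseteq Q\) for open \(V\subseteq Y\times\Hils\), such that
\begin{enumerate}
\item \(Q(Y\times\Hils)=Q\), and \(V\mapsto Q(V)\) preserves finite intersections and maps unions to closed sums;
\item \(Q(V)B\) is an ideal in \(B\) if \(V\) is \(G\)-invariant;
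\item if \(O\subseteq Y\) is open and \(V\cap sV'\subseteq O\times\Hils\), then
\[
Q(V)B_sQ(V')\subseteq\As\bigl(\SK\otimes\Cont_0(O)A_s\bigr);
\]
\item the class \(\alpha\in\E(B,\SK\otimes A[Y])\) of the inclusion is split surjective.
\end{enumerate}
\end{proposition}

We prepare the proof with three groups of estimates.

\subsection{The Bott--Dirac operator}

Let \(\Omega\in\Fock\) be the vacuum and let \(\varepsilon\) be the parity of the antisymmetric degree. Let \(\mathsf a(v)\) and \(\mathsf b(v)\) be the annihilation operators on the two tensor factors. For a self-adjoint operator \(k\) on \(\Hils\), let \(D(k)\) be the second quantisation of the odd operator \(\bigl(\begin{smallmatrix}0&k\\k&0\end{smallmatrix}\bigr)\). If \(k\) has an orthonormal eigenbasis \((v_i)\) with eigenvalues \(k_i\), then
\[
D(k)=\sum_i k_i\bigl(\mathsf a(v_i)^*\mathsf b(v_i)+\mathsf a(v_i)\mathsf b(v_i)^*\bigr).
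\]
The operator \(D(k)\) anticommutes with \(\varepsilon\), and its square is the second quantisation of \(k^2\oplus k^2\).

Assume that \(k\ge\eta>0\) and that \(k^{-1}\) is compact. The formula for the square shows that \(D(k)\) is self-adjoint with compact resolvent, that \(D(k)\Omega=0\), and that \(|D(k)|\ge\eta\) on \(\Omega^\perp\). Together with the Cauchy--Schwarz inequality, it also gives
\begin{equation}
\label{eq:relative}
\norm{D(k')\xi}\le\eta^{-1}\norm{k'}\,\norm{D(k)\xi},\qquad
\norm{\mathsf a(v)\xi}\le\norm{k^{-1}v}\,\norm{D(k)\xi}
\end{equation}
for bounded self-adjoint \(k'\), \(v\in\Hils\) and \(\xi\in\dom D(k)\). If \(k+k'\ge\eta\) as well, then \(D(k+k')=D(k)+D(k')\) with the same domain as \(D(k)\).

The Weyl operators \(W(\zeta)\defeq\exp(\mathsf a(\zeta)^*-\mathsf a(\zeta))\) for \(\zeta\in\Hils_\C\) satisfy
\begin{equation}
\label{eq:Weyl}
W(\zeta)D(k)W(\zeta)^*=D(k)-\mathsf b(k\zeta)-\mathsf b(k\zeta)^*\qquad\text{if }\zeta\in\dom k.
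\end{equation}
The perturbation has norm \(\norm{k\zeta}\). For a finite linear combination of eigenvectors, \eqref{eq:Weyl} follows from the canonical commutation relations. The general case follows by approximating \(\zeta\) in the graph norm and passing to resolvents.

Let \(\dot\kappa\) be the linear part of \(\kappa\in\Isom(\Hils)\) and let \(\Gamma(\dot\kappa)\) be the unitary that it induces on \(\Fock\). For \(\lambda\ge0\), the formula \(W_\lambda(\kappa)\defeq W(\lambda\kappa(0))\Gamma(\dot\kappa)\) defines a unitary representation of \(\Isom(\Hils)\). It is strongly continuous in \((\lambda,\kappa)\).

Choose compact symmetric subsets \(1\in L_1\subseteq L_2\subseteq\dotsb\) of \(\Isom(\Hils)\) with \(L_nL_n\subseteq L_{n+1}\), such that \(c\) maps every compact set into some \(L_n\). Then \(L\defeq\bigcup L_n\) is a group.

\begin{lemma}
\label{lem:h}
There is a self-adjoint operator \(h\ge0\) on \(\Hils\) with compact resolvent such that, for \(\kappa\in L\), the operator \(h_\kappa\defeq\dot\kappa h\dot\kappa^*-h\) is bounded and \(\kappa(0)\in\dom h\), and such that \(h_\kappa\) and \(h\kappa(0)\) are norm continuous on each \(L_n\).
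\end{lemma}

\begin{proof}
Let \((v_i)\) be an orthonormal basis. The projections onto the spans of its initial segments, viewed as constant functions, form an approximate unit in \(\Cont(L_n,\Comp(\Hils_\C))\). The function \(\kappa\mapsto\dot\kappa\) is a multiplier of this algebra. Convex combinations of an approximate unit may be chosen quasi-central \cite{Arveson}. So there are finite rank operators \(0\le e_n\le1\) on \(\Hils\) for which \(\dot\kappa e_n\dot\kappa^*-e_n\), \((1-e_n)\kappa(0)\) and \((1-e_n)v_i\) have norm at most \(2^{-n}\) for \(\kappa\in L_n\) and \(i\le n\).

Let \(h\defeq\sum_n(1-e_n)\), as a sum of quadratic forms. This form is closed and densely defined. For each \(N\), it is at least \(N\) on a subspace of finite codimension, so \(h\) has compact resolvent. The series \(h_\kappa=\sum(e_n-\dot\kappa e_n\dot\kappa^*)\) and \(h\kappa(0)=\sum(1-e_n)\kappa(0)\) have continuous terms and converge uniformly on each \(L_n\).
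\end{proof}

For \(t\ge1\) and \(\lambda>0\), put
\[
k_t\defeq t^{-1}+t^{-2}h,\qquad D_{t,\lambda}\defeq\lambda^{-1}D(k_t)+\theta\varepsilon,\qquad R_{t,\lambda}\defeq(D_{t,\lambda}+\ima)^{-1},
\]
where \(\theta\) is the coordinate on \(\R\). We have \(D_{t,\lambda}^2=\lambda^{-2}D(k_t)^2+\theta^2\). So \(f\mapsto f(D_{t,\lambda})\) is a \(^*\)-homomorphism \(\Cont_0(\R)\to\SK\). It is continuous in \(\lambda\). It extends continuously to \(\lambda=0\) by \(f\mapsto f\otimes p_\Omega\), where \(p_\Omega\) is the projection onto \(\Omega\). It is continuous in \(t\), uniformly in \(\lambda\), because the operators \(k_t\) commute and \(\norm{k_{t'}k_t^{-1}-1}\to0\) for \(t'\to t\).

Let \(L\) act on functions of \(\lambda\) by conjugation with \(W_\lambda\). Put \(w_\kappa\defeq\dot\kappa k_t\kappa^{-1}(0)\). By \eqref{eq:Weyl},
\[
\kappa\cdot D_{t,\lambda}=D_{t,\lambda}+\lambda^{-1}t^{-2}D(h_\kappa)+\mathsf b(w_\kappa)+\mathsf b(w_\kappa)^*.
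\]
The resolvent identity and \eqref{eq:relative} with \(k=\dot\kappa k_t\dot\kappa^*\) and \(\eta=t^{-1}\) give
\begin{equation}
\label{eq:resolvent}
\norm{\kappa\cdot R_{t,\lambda}-\kappa'\cdot R_{t,\lambda}}\le t^{-1}(1+\norm{w_\kappa})\norm{h_\kappa-h_{\kappa'}}+\norm{w_\kappa-w_{\kappa'}}.
\end{equation}
The right hand side does not depend on \(\lambda\). On \(L_n\), we have \(\norm{w_\kappa}=O(1/t)\). Hence
\begin{equation}
\label{eq:invariant}
\lim_{t\to\infty}\ \sup_{\lambda\ge0}\ \sup_{\kappa\in L_n}\norm{\kappa\cdot f(D_{t,\lambda})-f(D_{t,\lambda})}=0\qquad\text{for }f\in\Cont_0(\R).
\end{equation}

For \(v\in\Hils\), let \(\mathsf u_\lambda(v)\defeq W(\ima v/2\lambda)\). This is a representation of the additive group \(\Hils\). It transforms like the function \(y\mapsto e^{\ima\langle v,y\rangle}\) on \(\Hils\):
\begin{equation}
\label{eq:u}
\kappa\cdot\mathsf u_\lambda(v)=e^{-\ima\langle\dot\kappa v,\kappa(0)\rangle}\mathsf u_\lambda(\dot\kappa v).
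\end{equation}
We have \(\norm{(\mathsf u_\lambda(v)-1)\xi}\le\lambda^{-1}(\norm{\mathsf a(v)\xi}+\norm v\norm\xi)\). So \eqref{eq:relative} gives
\begin{equation}
\label{eq:tight}
\norm{(\mathsf u_\lambda(v)-1)R_{t,\lambda}}\le\norm{k_t^{-1}v}+\lambda^{-1}\norm v,
\end{equation}
and the same bound holds for \(R_{t,\lambda}^*\).

\subsection{The classical limit}

Let \(\tilde P\subseteq\Cont_\mathrm b([1,\infty),\SK)\) be generated by the functions \(\lambda\mapsto\mathsf u_\lambda(v)(\kappa\cdot R_{t,\lambda})\) for \(v\in\Hils\), \(\kappa\in L\) and \(t\ge1\). By \eqref{eq:resolvent}, \eqref{eq:u} and \eqref{eq:tight}, \(\tilde P\) is separable and \(L\)-invariant, and \(\kappa\mapsto\kappa\cdot p\) is continuous on each \(L_n\) for \(p\in\tilde P\). Let \(P\) be the image of \(\tilde P\) in \(\As\SK\). We omit the index \(\lambda\) for classes in \(P\).

\begin{lemma}
\label{lem:position}
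There is an \(L\)-equivariant map \(\Prim P\to\Hils\) that is continuous for the norm topology.
\end{lemma}

\begin{proof}
If \(v\in\dom h\), then conjugation by \(\mathsf u_\lambda(v)\) changes \(D_{t,\lambda}\) by an operator of norm \(\norm{k_tv}/2\lambda^2\), by \eqref{eq:Weyl}. So \(\mathsf u(v)\) commutes with \(R_t\) in \(\As\SK\). This extends to all \(v\) by \eqref{eq:tight}, and to the translates of \(R_t\) by \eqref{eq:u}. Thus \(\mathsf u(v)\) is a central multiplier of \(P\). It acts in an irreducible representation \(\pi\) by a scalar \(\chi_\pi(v)\), which depends continuously on \(\ker\pi\).

The open sets \(\{\pi:\norm{\pi(\kappa\cdot R_t)}>\eta\}\) for \(\kappa\in L\), \(t\ge1\) and \(\eta>0\) cover \(\Prim P\). On such a set, \eqref{eq:u} and \eqref{eq:tight} give
\[
\bigl|e^{-\ima\langle\dot\kappa v,\kappa(0)\rangle}\chi_\pi(\dot\kappa v)-1\bigr|\le\eta^{-1}\norm{k_t^{-1}v}.
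\]
So \(\chi_\pi\) is a continuous character, say \(\chi_\pi(v)=e^{\ima\langle v,y(\pi)\rangle}\). Differentiating at \(v=0\) gives \(|\langle v,\kappa^{-1}y(\pi)\rangle|\le\eta^{-1}\norm{k_t^{-1}v}\). Hence \(\kappa^{-1}y(\pi)\) lies in the image of the closed unit ball under \(\eta^{-1}k_t^{-1}\), which is norm compact. The functions \(e^{\ima\langle v,\cdot\rangle}\) separate points, so they generate the norm topology on any compact subset of \(\Hils\). Therefore \(y\) is continuous. It is equivariant by \eqref{eq:u}.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{pro:localise}}]
Let \(Q\defeq\Cont_0(Y)\otimes P\). Lemma~\ref{lem:position} gives a continuous map \(\Prim Q\to Y\times\Hils\). Let \(Q(V)\) be the ideal that corresponds to the preimage of \(V\). Then (1) holds. The groupoid \(G\) acts on \(Q\) through \(c\), and \(s\in\Bis\) maps the part of \(Q(V)\) over \(Y^{s^{-1}}\) onto \(Q(sV)\).

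For a section \(a\in\Cont_0(Y)A_s\), let \(\rho_\lambda(a)\) be the multiplier of \(\SK\otimes A[Y]\) given by the section \(\gamma\mapsto W_\lambda(c(\gamma))\otimes a(\gamma)\). By the universal property, this defines \(^*\)-homomorphisms \(\rho_\lambda\) on \(A[Y]\). They are strictly continuous in \(\lambda\ge0\). So they give a \(^*\)-homomorphism \(\rho\) to the multipliers of \(\As(\SK\otimes A[Y])\). If \(p\in\tilde P\), then \(p_\lambda W_\lambda(c(\gamma))\) is norm continuous in \((\lambda,\gamma)\). Hence
\begin{equation}
\label{eq:support}
P\,\rho(\Cont_0(O)A_s)\subseteq\As\bigl(\SK\otimes\Cont_0(O)A_s\bigr)
\end{equation}
for every open \(O\subseteq Y\).

Put \(B_s\defeq Q\,\rho(\Cont_0(Y)A_s)\). By construction, \(\rho(a)q=(s\cdot q)\rho(a)\) for \(a\in\Cont_0(Y)A_s\) and \(q\in\Cont_0(Y^{s^{-1}})\otimes P\). So the spaces \(B_s\) span a separable \(\Cst\)-algebra \(B\), and
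\[
Q(V)B_sQ(V')=Q(V\cap sV')\,\rho(\Cont_0(Y)A_s).
\]
This gives (2). Together with \eqref{eq:support}, it gives (3).

For \(f\in\Cont_0(\R)\) and \(a\in A[Y]\), put
\[
\Phi_{t,\lambda}(f\otimes a)\defeq f(D_{t,\lambda})\rho_\lambda(a)\in\SK\otimes A[Y].
\]
By \eqref{eq:invariant}, the commutator of the two factors tends to zero for \(t\to\infty\), uniformly in \(\lambda\ge0\). This holds first for compactly supported sections over a bisection, and then for all \(a\) by density. So the classes of \(\lambda\mapsto\Phi_{t,\lambda}\) in \(B\) define an asymptotic morphism \(\beta\) from \(\Cont_0(\R)\otimes A[Y]\) to \(B\), with parameter \(t\).

By the definition of the product in \cite{CH}, \(\alpha\circ\beta\) is represented by \(\Phi_{t,\lambda(t)}\) for a continuous function \(\lambda(t)\) that grows fast enough. The uniformity in \(\lambda\) shows that \(\Phi_{t,\mu\lambda(t)}\) for \(\mu\in[0,1]\) is a homotopy of asymptotic morphisms. Since \(W_0(\kappa)\) fixes \(\Omega\), its value at \(\mu=0\) is \(f\otimes a\mapsto f\otimes p_\Omega\otimes a\). This is invertible in \(\E\), so (4) holds.
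\end{proof}

\section{Decomposition of cross-sectional algebras}
\label{sec:main}

The three previous sections combine to give our main result.

\begin{theorem}
\label{the:main}
Let \(G\) be a second countable \'etale groupoid with locally compact Hausdorff unit space and with the Haagerup property. Let \(\A\) be a separable saturated Fell bundle over \(G\). Then \(\Cst(G,\A)\) belongs to the localising subcategory of \(\E\) generated by the algebras \(\Cst(H,\A)\) for small open subgroupoids \(H\subseteq G\).
\end{theorem}

\begin{proof}
Call this subcategory \(\mathcal L\). Take \(Z\), \(c\), \(Z^\sharp\) and \(V_{j,\tau}\) from Section~\ref{sec:Borel}. Apply Proposition~\ref{pro:localise} to \(Y=Z^\sharp\). We get asymptotic morphisms
\begin{equation}
\label{eq:chain}
B\xrightarrow{\ \alpha\ }\SK\otimes A[Z^\sharp]\xrightarrow{\ \sigma_2\ }\SK\otimes A[Z]\xrightarrow{\ \sigma_1\ }\SK\otimes A,
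\end{equation}
where \(\sigma_1\) and \(\sigma_2\) come from the two applications of Lemma~\ref{lem:sections}. All three are split surjective in \(\E\). Since \(\mathcal L\) is closed under retracts, it suffices to factor the composite through an object of \(\mathcal L\). We stabilise and apply Proposition~\ref{pro:glue}.

Let \(\Lambda\) be the countable set of functions \(\phi\) from finite subsets of \(\N\) to frames. Let \(e_{\phi\phi'}\) be the matrix units in \(\Comp\defeq\Comp(\ell^2\Lambda)\). Let \(\Lambda_I\) consist of the functions whose domain contains \(I\). Put
\[
V_\phi\defeq\bigcap_{j\in\dom\phi}V_{j,\phi(j)},\qquad
G_I(\phi,\phi')\defeq\bigcap_{j\in I}G(\phi(j),\phi'(j))\quad\text{for }\phi,\phi'\in\Lambda_I.
\]
Define systems in \(\Comp\otimes A\) and \(\Comp\otimes B\) by
\begin{align*}
A_I&\defeq\cspn\{e_{\phi\phi'}\otimes A(G_I(\phi,\phi')):\phi,\phi'\in\Lambda_I\},\\
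B_I&\defeq\cspn\{e_{\phi\phi'}\otimes Q(V_\phi)BQ(V_{\phi'}):\phi,\phi'\in\Lambda_I\}.
\end{align*}
Define systems in \(\Comp\otimes A[Z]\) and \(\Comp\otimes A[Z^\sharp]\) as preimages,
\[
A'_I\defeq\sigma_1^{-1}(\As A_I),\qquad A''_I\defeq\sigma_2^{-1}(\As A'_I).
\]
We use the tensor products of \(A_I\), \(A'_I\) and \(A''_I\) with \(\SK\) in the stabilisation of \eqref{eq:chain}. Then \(\sigma_1\) and \(\sigma_2\) respect the systems by definition.

\emph{The map \(\alpha\) respects the systems.} Let \(\phi,\phi'\in\Lambda_I\), \(s\in\Bis\) and \(U\defeq\rg(s\cap G_I(\phi,\phi'))\). By \eqref{eq:overlap} and \eqref{eq:sharp}, \(V_\phi\cap sV_{\phi'}\subseteq U^{\sharp\sharp}\times\Hils\). Proposition~\ref{pro:localise}.(3) gives
\[
Q(V_\phi)B_sQ(V_{\phi'})\subseteq\As\bigl(\SK\otimes\Cont_0(U^{\sharp\sharp})A_s\bigr).
\]
Now \(\sigma_2\) maps \(\Cont_0(U^{\sharp\sharp})A_s\) into \(\As(\Cont_0(U^\sharp)A_s)\), and \(\sigma_1\) maps \(\Cont_0(U^\sharp)A_s\) into \(\As(\Cont_0(U)A_s)\). We have \(\Cont_0(U)A_s\subseteq A(G_I(\phi,\phi'))\). Hence \(e_{\phi\phi'}\otimes\Cont_0(U^{\sharp\sharp})A_s\subseteq A''_I\), as required.

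\emph{The system \((B_I)\) is covering.} The sets \(V_j\) are invariant and cover \(Z^\sharp\times\Hils\). So \(J_j\defeq\Comp\otimes Q(V_j)B\) are ideals with dense sum. The subalgebra \(B_I\) is hereditary, being the compression of \(\Comp\otimes B\) by the algebra of multipliers \(\bigoplus_{\phi\in\Lambda_I}e_{\phi\phi}\otimes Q(V_\phi)\). Since \(\bigcup_{\phi\in\Lambda_I}V_\phi=\bigcap_{j\in I}V_j\), it generates the ideal \(\bigcap_{j\in I}J_j\).

\emph{Each \(A_I\) belongs to \(\mathcal L\).} Enumerate \(\Lambda_I=\{\phi_1,\phi_2,\dotsc\}\). The \(n\)th diagonal corner of \(A_I\) is \(A(H_n)\) for the small groupoid \(H_n\defeq G_I(\phi_n,\phi_n)\). Let \(N_n\) be the ideal in \(A_I\) generated by the first \(n\) diagonal corners. The union of these ideals is dense. The \(n\)th corner of \(N_{n-1}\) is \(A(H'_n)\), where
\[
H'_n\defeq\bigcup_{m<n}G_I(\phi_n,\phi_m)\,G_I(\phi_m,\phi_n).
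\]
This is the restriction of \(H_n\) to an open invariant subset, so it is small. The quotient \(N_n/N_{n-1}\) is Morita equivalent to \(A(H_n)/A(H'_n)\), which lies in \(\mathcal L\) by Lemma~\ref{lem:small}. Hence all \(N_n\) lie in \(\mathcal L\), and so does \(A_I\).

Proposition~\ref{pro:glue} now gives the desired factorisation.
\end{proof}

\subsection{K-theory and the Universal Coefficient Theorem}

A morphism of Fell bundles is a continuous, fibrewise linear map that preserves products and adjoints.

\begin{corollary}
\label{cor:going_down}
Let \(G\) be as in Theorem~\textup{\ref{the:main}} and let \(f\colon\A\to\A'\) be a morphism of Fell bundles over \(G\).
\begin{enumerate}
\item If \(\Cst(H,\A)\to\Cst(H,\A')\) is an \(\E\)-equivalence for all small \(H\), then so is \(\Cst(G,\A)\to\Cst(G,\A')\). The same holds for isomorphisms on \(\K\)-theory.
\item Let \(X\) have finite covering dimension. If \(\K_*(\Cst(\Gamma,\A))\to\K_*(\Cst(\Gamma,\A'))\) is invertible for all finite subgroups \(\Gamma\) of all isotropy groups of \(G\), then so is \(\K_*(\Cst(G,\A))\to\K_*(\Cst(G,\A'))\).
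\end{enumerate}
\end{corollary}

\begin{proof}
The fibrewise mapping cone \(\mathcal C\) of \(f\) is a Fell bundle. It is saturated because it is an extension of saturated bundles. Full cross-sectional algebras are exact, so they commute with mapping cones. The algebras that vanish in \(\E\) form a localising subcategory, and so do those with vanishing \(\K\)-theory. Thus (1) follows from Theorem~\ref{the:main} for \(\mathcal C\).

For (2), we must show that \(\K_*(\Cst(H,\mathcal C))=0\) for small \(H\). The size of the \(H\)-orbits is a bounded, lower semicontinuous, invariant function. By exactness, we may restrict \(H\) to a locally closed set where it is constant. There the orbit map is a finite covering of a finite-dimensional, second countable, locally compact Hausdorff space. This space embeds into a cube. So our algebra is a \(\Cont([0,1]^N)\)-algebra. Its fibres are zero or Morita equivalent to \(\Cst(\Gamma,\mathcal C)\) for the finite isotropy groups \(\Gamma\) of \(H\). Hence they have vanishing \(\K\)-theory.

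Any such algebra has vanishing \(\K\)-theory. Let \(N=1\). By the Mayer--Vietoris sequence, a class that is nonzero over a closed interval is nonzero over one of its halves. Repeated bisection and the continuity of \(\K\)-theory would then give a nonzero class in a fibre. The general case follows by induction on \(N\).
\end{proof}

Full \(\Cst\)-algebras are needed here unless \(G\) is amenable. For the groupoid in Example~\ref{exa:bundle} with a free non-Abelian group \(\Gamma\), the \(\K\)-theory of reduced crossed products is not even half exact (see \cite{HLS}).

\begin{corollary}
\label{cor:UCT}
Let \(G\) be a second countable \'etale groupoid with locally compact Hausdorff unit space.
\begin{enumerate}
\item Let \(G\) have the Haagerup property and let \(A_X\) be of type I; for instance, \(\A\) may be the line bundle of a twist. Then \(\Cst(G,\A)\) is \(\E\)-equivalent to a commutative \(\Cst\)-algebra. If it is nuclear, it satisfies the UCT.
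\item If the reduced \(\Cst\)-algebra of \(G\) is nuclear, then it satisfies the UCT.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the algebras \(\Cst(H,\A)\) for small \(H\) are of type I by Lemma~\ref{lem:small}. So they lie in the localising subcategory generated by \(\C\) (see \cite{RS}). By Theorem~\ref{the:main}, so does \(\Cst(G,\A)\). Every object of this subcategory is equivalent to a commutative \(\Cst\)-algebra with the same \(\K\)-theory. An \(\E\)-equivalence between nuclear \(\Cst\)-algebras is a \(\mathrm{KK}\)-equivalence \cite{CH}. This proves (1).

If the reduced \(\Cst\)-algebra of \(G\) is nuclear, then \(G\) is amenable and its full and reduced \(\Cst\)-algebras agree; this holds without the Hausdorff assumption by \cite{BGHL,BuMa}. So (2) follows from (1) and Lemma~\ref{lem:amenable}.
\end{proof}

Reduced \(\Cst\)-algebras of countable inverse semigroups are reduced \(\Cst\)-algebras of second countable \'etale groupoids \cite{Paterson}. So are those of foliations, up to Morita equivalence. Hence all nuclear algebras in these two classes satisfy the UCT.

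\begin{thebibliography}{99}

\bibitem{Arveson} W. Arveson, \emph{Notes on extensions of \(\Cst\)-algebras}, Duke Math. J. \textbf{44} (1977), 329--355.

\bibitem{BL} S. Barlak and X. Li, \emph{Cartan subalgebras and the UCT problem}, Adv. Math. \textbf{316} (2017), 748--769.

\bibitem{BP} C. B\"onicke and V. Proietti, \emph{Categorical approach to the Baum--Connes conjecture for \'etale groupoids}, J. Inst. Math. Jussieu \textbf{23} (2024).

\bibitem{BGHL} K. A. Brix, J. Gonzales, J. B. Hume, and X. Li, \emph{On Hausdorff covers for non-Hausdorff groupoids}, preprint (2025).

\bibitem{BE} A. Buss and R. Exel, \emph{Fell bundles over inverse semigroups and twisted \'etale groupoids}, J. Operator Theory \textbf{67} (2012), 153--205.

\bibitem{BuMa} A. Buss and D. Mart\'inez, \emph{Essential groupoid amenability and nuclearity of groupoid \(\Cst\)-algebras}, preprint (2025).

\bibitem{BM} A. Buss and R. Meyer, \emph{Crossed products for actions of crossed modules on \(\Cst\)-algebras}, arXiv:1304.6540.

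\bibitem{BMinv} A. Buss and R. Meyer, \emph{Inverse semigroup actions on groupoids}, Rocky Mountain J. Math. \textbf{47} (2017), 53--159.

\bibitem{BMZ} A. Buss, R. Meyer, and C. Zhu, \emph{Non-Hausdorff symmetries of \(\Cst\)-algebras}, Math. Ann. \textbf{352} (2012), 73--97.

\bibitem{CEO} J. Chabert, S. Echterhoff, and H. Oyono-Oyono, \emph{Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{14} (2004), 491--528.

\bibitem{CH} A. Connes and N. Higson, \emph{D\'eformations, morphismes asymptotiques et \(K\)-th\'eorie bivariante}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 101--106.

\bibitem{GHT} E. Guentner, N. Higson, and J. Trout, \emph{Equivariant \(E\)-theory for \(\Cst\)-algebras}, Mem. Amer. Math. Soc. \textbf{148} (2000), no.~703.

\bibitem{HK} N. Higson and G. Kasparov, \emph{\(E\)-theory and \(KK\)-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001), 23--74.

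\bibitem{HLS} N. Higson, V. Lafforgue, and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem{Kasparov} G. Kasparov, \emph{Hilbert \(\Cst\)-modules: theorems of Stinespring and Voiculescu}, J. Operator Theory \textbf{4} (1980), 133--150.

\bibitem{KS} G. Kasparov and G. Skandalis, \emph{Groups acting on buildings, operator \(K\)-theory, and Novikov's conjecture}, \(K\)-Theory \textbf{4} (1991), 303--337.

\bibitem{KLS} B. K. Kwa\'sniewski, K. Li, and A. Skalski, \emph{The Haagerup property for twisted groupoid dynamical systems}, J. Funct. Anal. \textbf{283} (2022).

\bibitem{Martinez} D. Mart\'inez, \emph{A Baum--Connes assembly map for essential semigroup crossed products}, arXiv:2606.24502.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology \textbf{45} (2006), 209--259.

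\bibitem{Nishikawa} S. Nishikawa, \emph{Direct splitting method for the Baum--Connes conjecture}, J. Funct. Anal. \textbf{277} (2019).

\bibitem{Paterson} A. L. T. Paterson, \emph{Groupoids, inverse semigroups, and their operator algebras}, Progr. Math., vol.~170, Birkh\"auser, 1999.

\bibitem{Renault} J. Renault, \emph{Topological amenability is a Borel property}, Math. Scand. \textbf{117} (2015), 5--30.

\bibitem{RS} J. Rosenberg and C. Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized \(K\)-functor}, Duke Math. J. \textbf{55} (1987), 431--474.

\bibitem{Timmermann} T. Timmermann, \emph{The Fell compactification and non-Hausdorff groupoids}, Math. Z. \textbf{269} (2011), 1105--1111.

\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, \(K\)-Theory \textbf{17} (1999), 215--264.

\end{thebibliography}
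\end{document}
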